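# Justification of Logarithmic Loss via the Computability of the Benefit of Side Information

Claude

*Autonomous unpublished manuscript*

**Abstract.** A decoder with its own side information predicts a memoryless source from two rate-limited messages. One comes from an encoder whose observation includes the source, and the other comes from a helper. We fix the source alphabet and the loss function, and ask whether the benefit of the helper can be computed from the joint distribution of the observations. We show that it can if and only if the loss is equivalent to a positive combination of logarithmic losses of nested quantizations of the source. For these losses the benefit has a single-letter formula. For every other loss, approximating it is as hard as the halting problem. In particular, logarithmic loss is the only nontrivial symmetric loss for which a computable coding theorem exists. The binary alphabet is no exception: the problem is already uncomputable for one bit under Hamming loss.

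## I. Introduction

Two kinds of argument are offered in favor of logarithmic loss: it obeys natural axioms, and hard coding problems become solvable under it. Both concern a loss only through the following function. Throughout, $\mathcal X$ is a finite set and logarithms are binary.

**Definition 1 (Bayes Envelope).** The Bayes envelope of a loss $\ell\colon\mathcal X\times\hat{\mathcal X}\to\bar{\mathbb R}$ is the concave function
$$\Phi(P)=\inf_{\hat x}\mathbb E_P[\ell(X,\hat x)].$$
We write $\Phi(X|V)=\mathbb E\,\Phi(P_{X|V})$. Logarithmic loss, $\ell(x,Q)=-\log Q(x)$, has the Shannon entropy as its envelope.

Jiao, Courtade, Venkat, and Weissman [1] turned the first argument into a uniqueness theorem. They studied the benefit of side information $\Phi(P_X)-\Phi(X|Y)$, which goes back to DeGroot [2]. For $|\mathcal X|\ge3$, they proved that it obeys a data processing axiom only if it is a multiple of $I(X;Y)$.

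The second argument has rested on examples. The best known, cited as motivation in [1], is the solution of two-encoder source coding under logarithmic loss by Courtade and Weissman [3]. An example cannot tell us whether other losses are intractable or are merely waiting for a better proof. The contribution of this paper is a uniqueness theorem for the second argument. It answers the following:

**Question 1 (Benefit of Coded Side Information).** Suppose that side information must be compressed before it is used. For which loss functions can its benefit be computed?

## II. Problem Formulation and Main Results

Let $(X_i,W_i,Y_i,Z_i)$, $i\ge1$, be i.i.d. with law $P$ on finite alphabets. In a code of length $n$, the *encoder* sends a function $M_1$ of $(X^n,W^n)$ and the *helper* sends a function $M_2$ of $Y^n$. The rate $R_j$ is $1/n$ times the logarithm of the size of the range of $M_j$. The *decoder* predicts each $X_i$ from $(M_1,M_2,Z^n)$. If a bit costs $a>0$ on the first link and $b>0$ on the second, the optimal total cost is
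$$\Lambda(P;a,b)=\inf_{n,\ \text{codes}}\Big\{aR_1+bR_2+\frac1n\sum_{i=1}^n\Phi(X_i|M_1,M_2,Z^n)\Big\}.\tag{1}$$
These numbers describe the supporting planes of the rate–distortion region. Let $\Lambda_0$ be the same cost with the helper removed. The *benefit* of $Y$ is
$$C(\ell,P;a,b)=\Lambda_0(P;a)-\Lambda(P;a,b).$$
The quantity studied in [1] is the limiting case in which $Z$ is constant, the encoder is silent, and the helper's bits are free.

We fix $\mathcal X$ and $\ell$. We assume throughout that $\Phi$ is finite, continuous, and computable, meaning that it can be evaluated to any accuracy and has a computable modulus of continuity. We call the benefit *computable* if some algorithm, given alphabets for $W,Y,Z$, a rational $P$, and positive rationals $a,b,\epsilon$, returns $C$ to within $\epsilon$.

**Definition 2 (Nested Logarithmic Loss).** A loss is *nested logarithmic* if, up to a linear function of $P_X$,
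$$\Phi(P_X)=\sum_{k=1}^r\alpha_k\,H\big(g_k(X)\,\big|\,g_{k-1}(X)\big).\tag{2}$$
Here $r\ge0$, $\alpha_1>\dots>\alpha_r>0$, the map $g_0$ is constant, and each $g_{k-1}$ is a function of $g_k$.

With $\alpha_{r+1}=0$, the right side of (2) equals $\sum_k(\alpha_k-\alpha_{k+1})H(g_k(X))$. It is the envelope of a weighted sum of logarithmic losses for successively finer descriptions of $X$.

**Theorem 1.** *The following are equivalent.*

1. *The benefit $C(\ell,P;a,b)$ is computable.*
2. *For all $P,a,b$, the cost $\Lambda$ is unchanged when the encoder is deprived of $W$.*
3. *The loss $\ell$ is nested logarithmic.*

*If they fail, the halting problem reduces to the computation of the benefit.*

**Corollary 1.** *Suppose that $\Phi$ is not linear, and that either $|\mathcal X|=2$ or $\Phi$ is invariant under permutations of $\mathcal X$. Then the benefit is computable if and only if $\Phi$ is a positive multiple of Shannon entropy plus a linear function.*

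Thus Hamming loss, squared error, and the Brier score all lead to uncomputable problems, even for a binary $X$. This contrasts with [1], where every symmetric loss on a binary alphabet satisfies the axiom.

On the tractable side the answer is explicit.

**Theorem 2.** *If $\Phi$ equals the right side of (2), then*
$$\Lambda(P;a,b)=\min_{P_{U|Y}}\Big\{b\,I(Y;U|Z)+\sum_{k=1}^r\min(a,\alpha_k)\,H\big(g_k(X)\,\big|\,g_{k-1}(X),U,Z\big)\Big\},\tag{3}$$
*where $U$ takes at most $|\mathcal Y|+1$ values.*

For logarithmic loss this gives
$$C=\max_{P_{U|Y}}\{\min(a,1)\,I(X;U|Z)-b\,I(Y;U|Z)\},$$
a conditional information bottleneck [4]. Theorem 2 follows from classical arguments. The substance of Theorem 1 is that no further losses can be added to the list.

The alphabets of $W,Y,Z$ are part of the input, and our proof uses all three variables. We make no claim about any one small source, or about the special case without $W$ and $Z$.

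Section III relates these results to earlier work. Section IV proves them using three lemmas, whose proofs are in the appendix.

## III. Coding Theorems: A Computational Viewpoint

Ahlswede and Körner [5] and Wyner [6] solved lossless coding with a helper. Wyner and Ziv [7] solved lossy coding with uncompressed side information. Lossy coding with a helper is listed as unsolved in [3]. The standard scheme for it is that of Berger and Tung [8], which Gastpar [9] extended to a decoder with side information.

Wagner, Kelly, and Altuğ [10] showed that the Berger–Tung scheme can be beaten. Shirani and Pradhan [11] identified a reason: short quantizers compress less well than long ones, but another terminal can predict their outputs. Our construction is built on this trade-off.

Körner [12] asked whether single-letter characterizations always exist. Agarwal [13] ruled out certain finite-letter formulas for channels with memory. Li proved that exact solvability of general coding networks is undecidable [14], and showed that capacity regions have first-order descriptions if cardinality bounds are given up [15]. In our problem the source is memoryless, only an approximation is requested, and the network, the target alphabet, and the loss are all fixed.

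A single-letter formula with computable cardinality bounds can be evaluated by an algorithm. By Theorem 1, for each loss that is not nested logarithmic, every such formula fails on some source. In particular, the Berger–Tung scheme is optimal in (1) for all sources exactly when the loss is nested logarithmic. For other losses there is not even a computable bound on the block length needed to come within $\epsilon$ of the optimum. The characterizations in [1] and [16] start from a sufficiency axiom. Here no invariance is postulated.

Our proof uses two published theorems, stated in the appendix. The first is the undecidability of subgroup tests, due to Bowen, Chapman, Lubotzky, and Vidick [17] and Bowen, Chapman, and Vidick [18], which builds on $\mathsf{MIP}^*=\mathsf{RE}$ [19]. The second is the AND-testing theorem of Filmus, Lifshitz, Minzer, and Mossel [20]. We also borrow the confusability argument of coding for computing [21], the proof of the leftover hash lemma [22], and the random ordering behind the Caro–Wei bound [23].

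## IV. Proof of Main Results

Subtracting a linear function from $\Phi$ changes $\Lambda$ by a computable amount and leaves $C$ unchanged. We therefore assume that $\Phi$ vanishes on point masses, so that $\Phi\ge0$.

Concavity, uniform continuity, and Pinsker's inequality give, for each $\epsilon>0$, a constant $C_\epsilon$ such that
$$0\le\Phi(X|D)-\Phi(X|D,D')\le\epsilon+C_\epsilon I(X;D'|D).\tag{4}$$
Also, $\Phi$ is a uniform limit of minima of finitely many linear functions, so the classical coding theorems for bounded distortion apply to it. In particular, by [7],
$$\Lambda_0=\min_{P_{V|XW}}\{a\,I(X,W;V|Z)+\Phi(X|V,Z)\},\qquad|\mathcal V|\le|\mathcal X||\mathcal W|+1.\tag{5}$$
Hence $C$ is computable if and only if $\Lambda$ is.

### A. Nested logarithmic losses

*Proof of Theorem 2.* Write $X_{(k)}=g_k(X)$ and $D=(M_2,Z^n)$. The envelope is a nonnegative combination of the entropies $H(X_{(k)})$. By subadditivity, the total loss is therefore at least
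$$\sum_k\alpha_kH(X_{(k)}^n|X_{(k-1)}^n,M_1,D).$$
Moreover, $nR_1\ge\sum_kI(X_{(k)}^n;M_1|X_{(k-1)}^n,D)$. So the total loss plus $anR_1$ is at least
$$\sum_k\min(a,\alpha_k)\,H(X_{(k)}^n|X_{(k-1)}^n,D).$$
This is a nonnegative combination of the entropies $H(X_{(k)}^n|D)$.

Put $U_i=(M_2,X^{i-1},(Z_j)_{j\ne i})$. Then $U_i-Y_i-(X_i,Z_i)$ is a Markov chain, and
$$H(X_{(k)}^n|D)\ge\sum_iH(X_{(k),i}|U_i,Z_i),\qquad nR_2\ge I(X^n,Y^n;M_2|Z^n)\ge\sum_iI(Y_i;U_i|Z_i).$$
This proves the lower bound. The support lemma gives the cardinality bound.

For achievability, let $s$ be the number of $k$ with $\alpha_k>a$. In the Berger–Tung scheme [8], [9], the helper conveys $U$ at rate $I(Y;U|Z)$, and the encoder conveys $X_{(s)}$ at rate $H(X_{(s)}|U,Z)$. The remaining loss is $\Phi(X|X_{(s)},U,Z)$, and the total is (3). ∎

Formula (3) is computable and does not involve $W$. So statement 3 of Theorem 1 implies statements 1 and 2.

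### B. Other losses: three lemmas

Assume from now on that $\ell$ is not nested logarithmic. The first lemma says that an encoder then gains by knowing what kind of side information the decoder holds.

Let $X$ be uniform, and let $O^0,O^1$ be the outputs of two channels with input $X$. For a test channel $P_{V|X}$, put
$$L_s(V)=a\,I(X;V|O^s)+\Phi(X|V,O^s),\qquad\beta_s=\min_VL_s(V).$$
For $x,y\ge0$, define the regret
$$\Delta(x,y)=\min_V\big\{x\,(L_0(V)-\beta_0)+y\,(L_1(V)-\beta_1)\big\}.$$
It suffices to allow $|\mathcal X|+1$ outputs, so these minima are attained and computable. The function $\Delta$ is homogeneous and nondecreasing, and $\Delta(1,y)$ is bounded in $y$.

**Lemma 1.** *There are a rational $a>0$ and two finite rational channels $O^0,O^1$ for which $\Delta(1,1)>0$.*

We fix these data. Then $\Delta(1,y)$ increases to a limit $\kappa\in(0,\infty)$.

Lemma 1 already refutes statement 2. Let $W$ be a fair bit independent of $X$, let $Z=(W,O^W)$, and let $Y$ be constant. By (5), depriving the encoder of $W$ raises the cost by $\Delta(1,1)/2$.

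The second lemma supplies an undecidable problem. A *template* consists of finitely many *types* $\tau=1,2,\dots$ and finitely many *labels* $\lambda$. Each label specifies numbers $k(\lambda,\tau)\in\{0,1,2\}$ and a preorder $\preceq_\lambda$ on the types. A *realization* assigns to each point $i\in[n]$ a label $\lambda_i$ and sets $B_\tau(i)\ni i$, called blocks. The point $i$ is *correct* if, for all types,

- $|B_\tau(i)|=k(\lambda_i,\tau)+1$;
- $B_\tau(j)=B_\tau(i)$ for every $j\in B_\tau(i)$;
- $B_{\tau'}(i)\subseteq B_\tau(i)$ whenever $\tau'\preceq_{\lambda_i}\tau$.

**Lemma 2.** *From a Turing machine one can compute a template with the following properties. If the machine halts, some realization has all its points correct. If there are realizations whose fraction of correct points is arbitrarily close to one, the machine halts.*

The third lemma converts a template into a game of compression and prediction. Put $(\rho_0,\rho_1,\rho_2)=(6,3,\tfrac32)$ and
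$$e_k(j)=\frac1{j+1}+\rho_k(1-0.9^j)\quad(0\le j\le6),\qquad e_k(\infty)=\frac{\rho_k}2.\tag{6}$$
Each $e_k$ has its unique minimum at $j=k$. The three minima are $1$, $4/5$, and $371/600$.

Let $m$ be a multiple of $600$, and put $m_\tau=2^\tau m$ and $\gamma=\sum_\tau m_\tau$. Let $\mathcal G=\prod_\tau\mathbb F_2^{m_\tau}$. Let $\mathcal U$ be the set of pairs $u=(\lambda,(u_\tau)_\tau)$ consisting of a label and an element of $\mathcal G$. Such a pair has the nonnegative integer cost
$$c(u)=\sum_\tau m_\tau\big(1-e_{k(\lambda,\tau)}(k(\lambda,\tau))\big).$$
A *test* is a pair $q=(\lambda,\tau)$, and its price is $w_q=m_\tau\rho_{k(\lambda,\tau)}$. Its value is
$$f_q(g,u)=(g_{\tau'}+u_{\tau'})_{\tau'\preceq_\lambda\tau}$$
if $u$ has label $\lambda$, and a blank otherwise. We encode the values of every test in a common set $[N]$.

For a random set $S$, the symbol $G_S$ denotes $S$ together with $(G_j)_{j\in S}$. A *strategy* of length $n$ has two parts.

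- The first is a random triple $(G^n,U^n,\Theta)$, where $G^n$ is uniform on $\mathcal G^n$, $U^n\in\mathcal U^n$, and the *hint* $\Theta$ satisfies $H(\Theta)\le n$.
- The second is a guessing rule. Independently of the triple, a set $S\subseteq[n]$ contains each point independently with probability $0.9$. For each $i$ and $q$, the rule sees $(\Theta,G_{S\setminus\{i\}})$ and either guesses $f_q(G_i,U_i)$ or passes.

The *error* of the strategy is $\frac1n\sum_{i,q}\mathbb P(\text{wrong guess at }i,q)$. Its *cost* is
$$\frac1nI(G^n;U^n)+\frac1n\sum_i\Big(\mathbb E\,c(U_i)+\sum_qw_q\,\mathbb P(\text{pass at }i,q)\Big).\tag{7}$$

A realization with all points correct gives a *canonical strategy*. Let $U_i$ have label $\lambda_i$ and components
$$U_{i,\tau}=\sum_{j\in B_\tau(i)}G_{j,\tau}.$$
The test $(\lambda_i,\tau)$ is determined by the $G_j$ with $j\in B_\tau(i)\setminus\{i\}$, and the rule passes only if one of these is unseen. Tests with other labels are blank. Each block contributes $m_\tau$ bits to $H(U^n)$. By (6), the error is zero and the cost is exactly $\gamma$.

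**Lemma 3.** *Suppose that, as $m\to\infty$, there are strategies with error $o(1)$ and cost at most $(1+o(1))\gamma$. Then the template has realizations whose fraction of correct points is arbitrarily close to one.*

### C. The source

We now make the helper choose $U^n$ and make the encoder do the guessing. The helper holds one long key for each $u\in\mathcal U$, and chooses $u$ by sending that key. The key decides which kind of side information the decoder can read. The encoder pays the regret $\Delta$ when it cannot predict the kind.

Let $\mathcal X_0$ be a minimal subset of $\mathcal X$ that supports a distribution with $\Phi>0$. It exists because $\Phi$ is not linear. By concavity, $\Phi>0$ at every distribution with support exactly $\mathcal X_0$. Fix distinct $x_0,x_1\in\mathcal X_0$.

Put $w=\sum_qw_q$. The parameters are $m$, a positive integer $L$, and rationals $0<\theta<1/2$ and $0<\zeta\le1/(2w)$. The helper observes
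$$Y=(G,K),\qquad K=(K_u)_{u\in\mathcal U},$$
where $G\in\mathcal G$ and the keys $K_u\in\mathbb F_2^{L+c(u)}$ are independent and uniform. Independently of $Y$, a letter is *visible* with probability $0.9$, and we write $S$ for the set of visible letters. Independently of both, it has one of three modes. All random choices below use fresh randomness.

- **Idle** (probability $1-\theta-\zeta$). Here $X=x_0$.
- **Lock** (probability $\theta$). Draw a fair bit $\phi$, and let $X$ be uniform on $\mathcal X_0\setminus\{x_\phi\}$. The decoder receives the *lock* $(s_u,\ \phi+\langle s_u,K_u\rangle)_u$, where the $s_u$ are uniform binary vectors.
- **Task** (probability $\zeta$). Let $X$ be uniform on $\mathcal X$, and generate $O^0,O^1$ from it. Draw a test $q$ with probability $w_q/w$, a uniform $\xi\in[N]$, and a coin that shows heads with probability $1/m$. For each $u$, set
$$O_u=\begin{cases}(1,O^1)&\text{if }f_q(G,u)\ne\xi,\\(0,O^0)&\text{if }f_q(G,u)=\xi\text{ and the coin shows heads},\\(2,X)&\text{otherwise.}\end{cases}$$
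Encode $O_u$ as a bit string of fixed length. The decoder receives $(h_u,\ O_u+h_uK_u)_u$, where the $h_u$ are uniform binary matrices.

Both $W$ and $Z$ contain the mode, the visibility bit, and, at a task letter, $(q,\xi)$. The variable $Z$ also contains what the decoder receives above. The variable $W$ also contains $G$ if the letter is visible and is not a task letter.

Compute a rational $\kappa_m$ with $\Delta(1,mN)\le\kappa_m\le\Delta(1,mN)+1/m$, and set
$$b=\frac{\zeta\kappa_m}{wmN},\qquad\beta=\frac{\beta_0}{mN}+\Big(1-\frac1N\Big)\beta_1.$$
We will prove that **the machine halts if and only if**
$$\Lambda(P;a,b)\le\zeta\beta+b(L+\gamma+1)\quad\text{for all }m,L,\theta,\zeta.\tag{8}$$

### D. If the machine halts

Use the canonical strategy on successive blocks of $n$ letters, and code over many blocks. The helper sends $U^n$ and the keys $K_{i,U_i}$, at rate $H(U^n)/n+L+\frac1n\sum_ic(U_i)$. The decoder recovers $\phi$ at each lock letter, so lock letters and idle letters incur no loss. At a task letter it recovers $O_{i,U_i}$.

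At a task letter the encoder applies the canonical guessing rule to the values of $G$ that it sees. It then uses one of three test channels:

- a minimizer of $L_0$, if it knows that $f_q=\xi$;
- a minimizer of $L_1$, if it knows that $f_q\ne\xi$;
- a minimizer for $\Delta(1,mN)$, if the rule passes.

The decoder can tell which channel was used from $Z^n$ and the first entry of $O_{i,U_i}$.

Apply (5) to whole blocks. Since $\xi$ is uniform, a task letter costs $\beta$ on average when the rule does not pass, and at most $\beta+\Delta(1,mN)/(mN)$ when it does. Hiding $G$ at other task letters raises each pass probability by at most $2\zeta$. The total cost is thus at most $\zeta\beta+b(L+\gamma+2\zeta w)$, which gives (8).

### E. If (8) holds

Fix $m$. We choose $L$ large, then $\theta$ small, and then $\zeta$ small. Take a code of cost at most $\zeta\beta+b(L+\gamma+2)$. All terms in (1) are nonnegative, and $b/\zeta$ depends only on $m$. Hence
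$$R_2\le L+O_m(1),\tag{9}$$
and both $R_1$ and the average loss tend to zero with $\zeta$.

**Step 1: The helper sends one key per letter.** Let $\Theta_0$ list the lock letters, with the keys, $\phi$, the lock, and $X$ at each. Its entropy per letter tends to zero with $\theta$. Let $\Theta_0^{-i}$ omit everything about letter $i$, and let $\nu_i$ be the posterior law of $K_i$ given $(M_2,\Theta_0^{-i})$. For a law $\nu$ on key tuples, let $\psi(\nu)$ be $\Phi(X|\text{lock})$ at a lock letter with $K\sim\nu$. We claim that
$$\frac1n\sum_i\mathbb E\,\psi(\nu_i)\to0\quad\text{as }\zeta\to0.\tag{10}$$

Let $\Theta_1$ consist of $M_1$, the set of task letters, and $Z$ at those letters. Then $H(\Theta_1)/n\to0$. Let $X_i'$ equal $X_i$ at lock letters and $x_0$ elsewhere. The chain rule gives
$$\sum_iI\big(X_i';\Theta_1\,\big|\,M_2,\text{locks},S,X'^{\,i-1}\big)\le H(\Theta_1).$$
The decoder's data are a function of $(M_2,\text{locks},S,\Theta_1)$, and its average loss tends to zero. By (4), so does the average of $\Phi(X_i'|M_2,\text{locks},S,X'^{\,i-1})$. The set $S$ is independent of the other variables here and may be dropped. Conditioning further on $\Theta_0^{-i}$ lowers this quantity to $\theta\,\mathbb E\psi(\nu_i)$, which proves (10).

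Call a family of key tuples *intersecting* if any two members agree in some coordinate. Two tuples that differ in every coordinate produce, with positive probability, the same lock from opposite values of $\phi$. If both lie in the support of $\nu$, the posterior of $X$ then has support $\mathcal X_0$. So $\psi(\nu)=0$ only if $\nu$ has intersecting support. Let $\mathcal K_i$ be an intersecting family of largest $\nu_i$-mass. By (10), continuity of $\psi$, and compactness,
$$\frac1n\sum_i\mathbb P(K_i\notin\mathcal K_i)\to0.\tag{11}$$

Call $\mathcal K_i$ a *star* if all its members agree in one coordinate, and let $U_i$ be such a coordinate. Otherwise choose $U_i$ arbitrarily. Thus $U^n$ is a function of $(M_2,\Theta_0)$.

A star has uniform measure at most $2^{-L-c(U_i)}$. Any other intersecting family has measure at most $|\mathcal U|^22^{-2L}$. To see this, fix a member $z$ and, for each $u$, a member $z^u$ that differs from $z$ at $u$. Every member agrees with $z$ at some $u$, and then agrees with $z^u$ at a different coordinate. For large $L$ the bound is at most $2^{-3L/2-\max c}$.

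A law that gives mass $p$ to a set of uniform measure $2^{-s}$ has divergence at least $ps-h(p)$ from the uniform law, where $h$ is binary entropy. By independence,
$$H(M_2,\Theta_0)\ge I(G^n;U^n)+\sum_iI(K_i;\mathcal K_i,U_i).$$
With (11), this gives, for small $\theta$ and $\zeta$,
$$R_2\ge\frac1nI(G^n;U^n)+L+\frac1n\sum_i\Big(\mathbb E\,c(U_i)+\frac L2\,\mathbb P(\mathcal K_i\text{ is not a star})\Big)-1.\tag{12}$$

**Step 2: The other ciphertexts are useless.** Put $\Pi=(G^n,M_2,\Theta_0,(K_{i,U_i})_i)$. By (9) and (12), non-stars have average probability $O_m(1/L)$. With (11), it follows that $H((K_{i,U_i})_i|M_2,\Theta_0)=O_m(n)$. Hence $I(K^n;\Pi)\le nL+O_m(n)$.

Let $\delta_i$ be the divergence from uniform of the law of $(K_{i,u})_{u\ne U_i}$ given $(\Pi,K^{i-1})$. By the chain rule, $\sum_i\mathbb E\delta_i=O_m(n)$. Outside a set of mass at most $2(\delta_i+1)/L$, this law has density at most $2^{L/2}$ relative to the uniform law.

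On that bounded part, consider a nontrivial character of the *pads* $(h_uK_{i,u})_{u\ne U_i}$. Its squared mean, averaged over the matrices, is the probability that two independent samples agree in all the keys it involves. This is at most $2^{-L/2}$. The number of characters depends only on $m$. So, given $\Pi$, $K^{i-1}$, and the matrices, the entropy of the pads falls short of its maximum by at most $\eta$ on average over $i$, where $\eta\to0$ as $L\to\infty$.

Let $T$ be the set of task letters, and put $O_i=O_{i,U_i}$ for $i\in T$. Let $E$ consist of $W^n$ and the values of $X$ outside $T$. Then $M_1$ is a function of $(E,X_T)$. Given $(\Pi,E,O_T)$, the variables $X_i$, $i\in T$, are independent, and the law of each depends only on $O_i$. The only further information about them in $Z^n$ lies in the ciphertexts with $u\ne U_i$. It is at most the entropy deficit of their pads.

Given $\Pi$, the variable $E$ and the plaintexts are independent of the keys, and each letter lies in $T$ with probability at most $2\zeta$. Therefore
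$$I(X_T;\Pi,Z^n\,|\,O_T,E,M_1)\le I(X_T;\Pi,Z^n\,|\,O_T,E)\le2\zeta\eta n.\tag{13}$$

**Step 3: The encoder guesses.** For $i\in T$, let $E_i$ consist of $E$, the $O_j$ with $j\in T\setminus\{i\}$, and the $X_j$ with $j\in T$ and $j<i$. Apply the chain rule to $nR_1\ge I(X_T;M_1|O_T,E)$ and to (13), and use (4). It follows that $aR_1$ plus the average loss is at least
$$\frac\zeta n\sum_i\Big(a\,I(X_i;M_1|O_i,E_i)+\Phi(X_i|M_1,O_i,E_i)\Big)-\zeta(\epsilon+2C_\epsilon\eta),\tag{14}$$
where the $i$th summand is conditioned on $i\in T$. Choose $\epsilon$, and then $L$, so that the last term is at most $b$.

Given $E_i$, the variable $X_i$ is uniform and independent of the first entry of $O_i$. Also, $M_1-X_i-O_i$ is a Markov chain, because the later $X_j$ are conditionally independent of $(X_i,O_i)$. So $M_1$ is the output of a test channel.

Let $\pi_{i,q}$ be the law of $f_q(G_i,U_i)$ given $E_i$. It does not depend on $q_i$, $\xi_i$, or the visibility of $i$. For $q_i=q$ and $\xi_i=\xi$, the first entry of $O_i$ is $0$ with probability $\pi_{i,q}(\xi)/m$ and is $1$ with probability $1-\pi_{i,q}(\xi)$. Averaging over $(q_i,\xi_i)$ shows that (14) is at least
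$$\zeta\beta-b+\frac b{\kappa_mn}\sum_{i,q}w_q\,\mathbb E\Big[\sum_\xi\Delta\big(\pi_{i,q}(\xi),\,m(1-\pi_{i,q}(\xi))\big)\,\Big|\,i\in T\Big].\tag{15}$$

We now define a strategy. Its hint consists of $\Theta_0$, $T$, and $(q_j,\xi_j,O_j,X_j)_{j\in T}$. The hint has entropy at most $n$ for small $\theta$ and $\zeta$, and $S$ is independent of $(G^n,U^n,\Theta)$.

From $(\Theta,G_{S\setminus\{i\}})$, the rule computes $\pi_{i,q}$ as if $i$ were a task letter. It guesses $\xi$ if $\pi_{i,q}(\xi)>1-m^{-1/2}$, and it passes if there is no such $\xi$. When it passes, the sum over $\xi$ in (15) is at least $\Delta(1,\sqrt m)$.

The joint law of $G^n$, $U^n$, and the data that the rule uses is the same whether $i$ is idle or a task letter. Removing the conditioning on $i\in T$ therefore changes probabilities by at most $\theta$. Take $\theta\le\min(1/m,1/w)$. The error then tends to zero as $m\to\infty$.

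Finally, add $b$ times (12) to (15), and compare with the cost of the code. The cost (7) is at most
$$\frac{\kappa_m}{\Delta(1,\sqrt m)}\,(\gamma+5)=(1+o(1))\gamma,$$
since the numerator and denominator both tend to $\kappa>0$. By Lemmas 3 and 2, the machine halts.

### F. Conclusion of the proofs

The right side of (8) is computable. Given a way to approximate $C$, and hence $\Lambda$, we can search through all parameters and accuracies for a violation of (8). The search succeeds exactly when the machine does not halt. Running the machine alongside the search decides the halting problem. This proves Theorem 1. ∎

For Corollary 1, restrict (2) to distributions on two symbols. It equals $\alpha_k$ times binary entropy, where $k$ is the first level that separates the symbols, and it vanishes if no level does. Under either hypothesis this coefficient is the same for all pairs. All pairs are therefore first separated at the same level $k$, and $\Phi=\alpha_kH$. ∎

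## Appendix: Proof of Lemmas

### A. Proof of Lemma 1

Fix $a>0$. Identify a channel $V$, with arbitrary output alphabet, with the law of its posterior under the uniform prior. These laws form a compact set. The cost $aI(X;V)+\Phi(X|V)$ under a prior $p$ is jointly continuous in $p$ and the channel. Call $V$ *universal* if it minimizes this cost for every prior.

Suppose that a universal channel exists for every rational $a>0$. We show that $\ell$ is then nested logarithmic.

Let $V$ be universal. Appending a conditionally independent copy of $V$ to any channel cannot raise the cost. Indeed, under each posterior, observing the copy is at least as good as observing nothing. So any number of independent copies of $V$ form a universal channel. In the limit they reveal exactly the class $g(X)$, where two symbols are in the same class if they give $V$ the same law. Hence a deterministic quantizer $g$ is universal.

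There are finitely many quantizers, and each is universal on a closed interval of prices, possibly empty. These intervals cover the positive rationals, and hence all of $(0,\infty)$. So there are $\infty=\alpha_0>\alpha_1>\dots>\alpha_{r+1}=0$ and quantizers $g_0,\dots,g_r$ such that, for every prior, the optimal cost is
$$aH(g_k(X))+\Phi(X|g_k(X))\qquad\text{when }\alpha_{k+1}\le a\le\alpha_k.$$
Letting $a\to\infty$ shows that $g_0$ is constant. Letting $a\to0$ shows that $\Phi(X|g_r(X))=0$. The optimal cost is concave in $a$, so $H(g_{k-1}(X))\le H(g_k(X))$ for every prior. Thus $g_{k-1}$ is a function of $g_k$. Equating the two expressions at $a=\alpha_k$ and summing over $k$ gives (2), contrary to our assumption.

So some rational $a$ has no universal channel. By compactness, finitely many rational priors have no common minimizer. Choose a minimal such family $p_0,\dots,p_s$, so that $s\ge1$.

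To a prior $p$, associate the channel that erases $X$ with probability $p(X)$ and reveals it otherwise. With this side information and uniform $X$, a test channel costs $1/|\mathcal X|$ times its cost under $p$. Let $O^0$ be the channel of $p_0$. Let $O^1$ pick $j\in\{1,\dots,s\}$ uniformly, reveal $j$, and apply the channel of $p_j$. By minimality, the minimizers of $L_1$ are exactly the common minimizers for $p_1,\dots,p_s$. None of them minimizes $L_0$, so $\Delta(1,1)>0$. ∎

### B. Proof of Lemma 2

Let $\mathcal R$ be a finite subset of a finitely generated free group, and let $\mathcal D$ be a family of subsets of $\mathcal R$. In a right action of the group, a point $x$ *passes* if $\{v\in\mathcal R:xv=x\}\in\mathcal D$.

**Theorem ([17], [18]).** *From a Turing machine one can compute a free group and a pair $(\mathcal R,\mathcal D)$ with the following properties. If the machine halts, there is a nonempty finite action in which every point passes. Otherwise there is $\epsilon>0$ such that, in every finite action, at least a fraction $\epsilon$ of the points fail.*

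This is the main theorem of [18] combined with the reduction to subgroup tests in [17]. We have merged the finitely many challenges of the test by conjunction. Enlarging $\mathcal R$, we assume that it is closed under prefixes and contains the identity $e$, the generators, and their inverses. We also assume that every member of $\mathcal D$ contains $e$.

*The template.* The *edge types* are $\mathsf a_v,\mathsf b_v,\mathsf c_v,\mathsf d_{v,r}$, for $v\in\mathcal R$ and $r\in\{1,2,3\}$. Each *triangle type* has three edge types as its sides:

- $\mathsf T_{v,s}$, for $v,s,vs\in\mathcal R$, has sides $\mathsf a_v,\mathsf c_s,\mathsf b_{vs}$;
- $\mathsf N_{v,r}$, for $v\ne e$, has sides $\mathsf a_v,\mathsf a_e,\mathsf d_{v,r}$.

A label has a *layer* in $\{0,1,2\}$ and declares some types *active*. We set $k=1$ for active edge types, $k=2$ for active triangle types, and $k=0$ for inactive types. For each active triangle type, the label *selects* two of its sides, which must be active, and places them below that type in the preorder. We allow all labels that obey two rules.

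1. Every $\mathsf T_{v,s}$ is active. Layer 0 selects $\mathsf a_v,\mathsf b_{vs}$; layer 1 selects $\mathsf a_v,\mathsf c_s$; and layer 2 selects $\mathsf b_{vs},\mathsf c_s$.
2. A label in layer 0 carries a set $D\in\mathcal D$. For $v\in D$ it declares $\mathsf a_v\preceq\mathsf a_e$. For $v\in\mathcal R\setminus D$ it activates some $\mathsf N_{v,r}$ and selects $\mathsf a_v,\mathsf a_e$ there.

The preorder is generated by these relations.

*If the machine halts.* Take an action on $\Omega$ in which every point passes, and use the points $\Omega\times\{0,1,2\}$. Let $\mathsf a_v$ pair $(x,0)$ with $(xv,1)$, let $\mathsf b_v$ pair $(x,0)$ with $(xv,2)$, and let $\mathsf c_v$ pair $(x,1)$ with $(xv,2)$. The blocks of $\mathsf T_{v,s}$ are $\{(x,0),(xv,1),(xvs,2)\}$.

For each $v$, color the points moved by $v$ with three colors so that $x$ and $xv$ always differ. If $x$ has color $r$, make $\{(x,1),(xv,1)\}$ a block of $\mathsf d_{v,r}$, and add $(x,0)$ to obtain a block of $\mathsf N_{v,r}$. Blocks of the same type are disjoint. All remaining blocks are singletons. With the labels these blocks determine, and with $D$ the set of words fixing $x$, every point is correct.

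*The converse.* Suppose that all but $o(n)$ points are correct. A point lies in the blocks of only boundedly many correct points, because those points lie in its own blocks. So for almost every point, all points within any fixed number of block steps are correct.

Consider a triangle block with three correct members. They make six selections of sides. An edge type can be selected by at most two of them, since it pairs points. Hence each side is selected by exactly two members and joins those two. The three sides are therefore three different pairs. In a block of $\mathsf T_{v,s}$ the three layers are different.

It follows that layer 0, which we call $\Omega$, has $(1/3+o(1))n$ points. Write $i\mathsf a$ for the partner of $i$ under the edge type $\mathsf a$. For almost all $i\in\Omega$,
$$i\,\mathsf a_v\mathsf c_s=i\,\mathsf b_{vs}.$$
Define $i\sigma_v=i\,\mathsf a_v\mathsf a_e$. Outside $o(n)$ points this is an injection from $\Omega$ to itself. With $i'=i\sigma_v$, we have for almost all $i$
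$$i'\mathsf a_s\mathsf c_e=i'\mathsf b_s=i'\mathsf a_e\mathsf c_s=i\,\mathsf a_v\mathsf c_s=i\,\mathsf b_{vs}=i\,\mathsf a_{vs}\mathsf c_e.$$
Hence $i\sigma_v\sigma_s=i\sigma_{vs}$, and also $i\sigma_e=i$.

Modify the maps of the generators on $o(n)$ points to make them permutations. By induction on prefixes, each $v\in\mathcal R$ acts as $\sigma_v$ on almost all points of the resulting action. By rule 2, for almost all $i$ we have $i\mathsf a_v=i\mathsf a_e$ exactly when $v$ belongs to the set $D$ carried by $i$. So almost every point passes, and the machine halts. ∎

### C. Proof of Lemma 3

Concatenating independent copies, we may assume that $n\to\infty$. All limits are taken along a fixed nonprincipal ultrafilter on the values of $m$. Counts of size $o(n)$ are meant in expectation. A *$t$-sample* is a subset of $[n]$, independent of $(G^n,U^n)$, that contains each point independently with probability $t$.

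Fix a type $\tau$ in Steps 1–4. Let $\lambda_i$ be the label of $U_i$, and put
$$F_i=\big(\lambda_i,\ f_{(\lambda_i,\tau)}(G_i,U_i)\big).$$
This variable has $O(m)$ bits. For random sets $A$ and $S$, which may depend on $(G^n,U^n)$, call $A$ *cheap for $S$* if
$$H(F_A|G_S)=o(nm).$$
Naming a set takes only $n$ bits. So cheapness survives passing to subsets of $A$, taking finite unions, changing $o(n)$ points of $A$, and enlarging $S$. Moreover,
$$\text{if $A$ is cheap for $S$ and for $S'$, then it is cheap for $S\cap S'$.}\tag{16}$$
Indeed, conditionally on $(S,S')$,
$$H(F_A|G_{S\cap S'})\le H(F_A|G_S)+H(F_A|G_{S'})+I(G_S;G_{S'}|G_{S\cap S'}).$$
The last term is at most the entropy deficit of $G^n$ given $(S,S')$, which is at most $2n$.

**Step 1: Maximal cheap sets.** Let $S$ be a $t$-sample, with $t\in\{1/2,1/4\}$. Among the sets $A\subseteq[n]\setminus S$ that are cheap for $S$, some set maximizes $\lim\mathbb E|A|/n$. To obtain it, diagonalize a sequence that approaches the supremum.

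Take two copies of this set that are conditionally independent given $(G^n,U^n,S)$. Their union is cheap, so they differ in $o(n)$ points. We may therefore replace the set by a deterministic function $A_t(S)$ of $(G^n,U^n,S)$, keeping the points of conditional probability above $1/2$. By maximality and closure under unions, every set that avoids $S$ and is cheap for $S$ lies in $A_t(S)$, up to $o(n)$ points.

**Step 2: Neighbors.** We use the following result.

**Theorem ([20]).** *For every $\delta>0$ there is $\epsilon>0$ such that the following holds in every dimension. If a Boolean function $g$ satisfies $g(x\wedge y)=g(x)\wedge g(y)$ with probability at least $1-\epsilon$, for independent uniform $x,y$, then $g$ is $\delta$-close under the uniform measure to a constant or to an AND of coordinates.*

Let $S,S'$ be independent $\frac12$-samples. By (16), $A_{1/2}(S)\cap A_{1/2}(S')$ is cheap for $S\cap S'$. In the other direction, $A_{1/4}(S\cap S')$ is cheap for both $S$ and $S'$. So these two sets agree outside $S\cup S'$, up to $o(n)$ points.

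Given $(G^n,U^n)$ and $i$, define a function of $S\subseteq[n]\setminus\{i\}$ by
$$g_i(S)=\begin{cases}\mathbf 1\{i\in A_{1/2}(S)\}&\text{if }|S|\ge3n/8,\\\mathbf 1\{i\in A_{1/4}(S)\}&\text{otherwise.}\end{cases}$$
Condition on $i\notin S\cup S'$, an event of probability $1/4$. Then $g_i(S\cap S')=g_i(S)g_i(S')$ with average probability $1-o(1)$. By the theorem, for all but $o(n)$ points, $g_i$ is $o(1)$-close to zero or to $\mathbf 1\{J\subseteq S\}$ for some $J\not\ni i$.

If there is such a $J$ with $|J|\le6$, put $J_i=J$. Otherwise call $J_i$ *infinite*, and regard it as contained in no set. The sets $J_i$ may depend on $(G^n,U^n)$. Up to errors of average size $o(1)$, and conditionally on $i\notin S$:

- for finite $J_i$ and $t\in\{1/2,1/4\}$, we have $i\in A_t(S)$ if and only if $J_i\subseteq S$;
- for infinite $J_i$, the probability that $i\in A_{1/2}(S)$ is at most $2^{-7}$.

The case $t=1/4$ follows from the case $t=1/2$ and the product relation.

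**Step 3: Neighbors suffice for arbitrary sets.** We claim that, for *every* random set $S_0$,
$$A(S_0)=\{i\notin S_0:J_i\subseteq S_0\}\quad\text{is cheap for }S_0.\tag{17}$$
Construct $S$ and $S'$ point by point. A point of $S_0$ goes into both with probability $1/4$, and otherwise into neither. A point outside $S_0$ goes into $S$ alone or into $S'$ alone with probability $1/4$ each, and otherwise into neither. Each of $S,S'$ is a $\frac14$-sample, and $S\cap S'\subseteq S_0$.

Consider the points $i\in A(S_0)$ with $J_i\subseteq S\cap S'$ and $i\notin S\cup S'$. By Step 2, they form a set that is cheap for $S$ and for $S'$. By (16), it is cheap for $S_0$. It contains each point of $A(S_0)$ with probability at least $4^{-6}/2$. A union of sufficiently many independent repetitions covers all but an arbitrarily small fraction of $A(S_0)$. This proves (17).

**Step 4: The cost of passing.** Let $S$ be the $0.9$-sample of the game. Let $A$ be the set of $i\notin S$ at which the test $(\lambda_i,\tau)$ is guessed correctly. Given $G_S$, the variable $F_A$ is determined by the hint, the set $A$, and the labels. These have entropy $O(n)$, so $A$ is cheap for $S$.

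Put $p_i=\mathbb P(i\in A\mid i\notin S,G^n,U^n)$. This is the conditional probability of a correct guess at $i$. We claim that, up to errors of average size $o(1)$,
$$p_i\le0.9^{|J_i|}\ \text{ for finite }J_i,\qquad p_i\le\tfrac12\ \text{ for infinite }J_i.\tag{18}$$

For the first bound, take an independent $\frac59$-sample $S'$. By (16) and (17), $A\cap A(S')$ is cheap for the $\frac12$-sample $S\cap S'$. By Steps 1 and 2, all but $o(n)$ of its points have $J_i\subseteq S$. Each point with finite $J_i$ lies in $A(S')$ with probability bounded below. So only $o(n)$ points of $A$ have a finite $J_i\not\subseteq S$.

For the second bound, take seven copies of $(S,A)$ that are conditionally independent given $(G^n,U^n)$. Since $0.9^7<1/2$, the intersection of the seven samples can be enlarged at random to a $\frac12$-sample $S''$. The intersection of the seven copies of $A$ is cheap for $S''$. Condition on $i$ lying in none of the eight samples. Steps 1 and 2 then give $p_i^7\le2^{-7}+o(1)$, with the error averaged over $i$ and $(G^n,U^n)$.

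**Step 5: The rate.** Now let the type vary, and write $J_{i,\tau}$. For a coloring $\chi\colon[n]\to[r]$, define
$$\operatorname{sc}(\chi)=\sum_{i,\tau:\ J_{i,\tau}\text{ finite}}2^\tau\,\mathbf 1\{\chi(j)<\chi(i)\text{ for all }j\in J_{i,\tau}\}.$$
For fixed $r$ and any random coloring, even one that depends on $(G^n,U^n)$,
$$I(G^n;U^n)\ge m\,\mathbb E\operatorname{sc}(\chi)-o(nm).\tag{19}$$
To prove this, describe $G^n$ given $U^n$ by naming $\chi$ and then revealing the color classes in order. If $(i,\tau)$ is counted in the score, then $G_{i,\tau}$ is determined by $U_i$ and the variable $F_i$ of type $\tau$. By (17), applied to the union of the earlier classes, these components cost $o(nm)$ bits in total. Every other component costs at most its length $2^\tau m$.

Take $\chi$ uniformly random and let $r\to\infty$. A pair with finite $J_{i,\tau}$ then contributes $2^\tau/(|J_{i,\tau}|+1)$. Combine this with (18) and the vanishing error. The cost (7) is at least
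$$\gamma+\frac1n\,\mathbb E\sum_{i,\tau}m_\tau\big(e_k(|J_{i,\tau}|)-e_k(k)\big)-o(m),\qquad k=k(\lambda_i,\tau).$$
Call $(i,\tau)$ *regular* if $|J_{i,\tau}|=k(\lambda_i,\tau)$. The minima in (6) are strict, so all but $o(n)$ pairs are regular. The bound on the rate must also be tight:
$$I(G^n;U^n)\le m\,\mathbb E\sum_{(i,\tau)\text{ regular}}\frac{2^\tau}{|J_{i,\tau}|+1}+o(nm).\tag{20}$$

**Step 6: The blocks.** Put $B_\tau(i)=\{i\}\cup J_{i,\tau}$ for regular pairs, and $B_\tau(i)=\{i\}$ otherwise. From now on the score counts only regular pairs, and we use it for linear orders as well as colorings. Call $i$ *neutral* if moving $i$ in a linear order never changes the score.

We claim that all but $o(n)$ points are neutral. Fix $d$. Only $O(n/d)$ points belong to $B_\tau(j)$ for more than $d$ pairs $(j,\tau)$. Among the other points that are not neutral, choose a fraction at least $1/(2d+1)$ so that no two lie in a common block. Start from a uniformly random coloring, and recolor each chosen point optimally. The gains are nonnegative and add up.

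Each chosen point interacts with at most $2d$ others. For some order of those points, two of its positions give scores that differ by at least one. For large $r$, with probability bounded below in terms of $d$, the coloring produces that order, leaves a free color in every gap, and puts the chosen point in the worse position. So each expected gain is at least a positive constant depending only on $d$.

By (19) and (20), the total expected gain is at most $O(n/r)+o(n)$. Letting $r\to\infty$ and then $d\to\infty$ proves the claim.

Let $i$ be neutral. Compare an order that begins $i,j$ with the order obtained by exchanging these two points. This gives
$$\sum_{\tau:\,B_\tau(i)=\{i,j\}}2^\tau=\sum_{\tau:\,B_\tau(j)=\{i,j\}}2^\tau.$$
Comparing orders that begin $l,i,j$ and $l,j,i$ then gives the same identity for the block $\{i,j,l\}$. Binary expansions are unique, so $B_\tau(j)=B_\tau(i)$ for every $j\in B_\tau(i)$.

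Finally, suppose that $\tau'\preceq_{\lambda_i}\tau$. By transitivity, the variable $F_i$ of type $\tau$ determines the one of type $\tau'$. By Steps 1 and 2, for a $\frac12$-sample $S$ avoiding $i$, the inclusion $J_{i,\tau}\subseteq S$ implies $J_{i,\tau'}\subseteq S$, except at $o(n)$ points where both pairs are regular. If $J_{i,\tau'}\not\subseteq J_{i,\tau}$, this implication fails with probability bounded below. So the required inclusions of blocks hold at all but $o(n)$ points.

The expected number of incorrect points is therefore $o(n)$. Fixing a suitable value of $(G^n,U^n)$ gives the required realizations. ∎
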